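\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Pos}{\mathcal{P}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\oC}{\overline{C}}
\newcommand{\Mar}{\mathsf{M}}
\newcommand{\conv}{\operatorname{conv}}

\title[Tameness of affine manifolds and Clifford--Klein forms]{Tameness of complete affine manifolds and Clifford--Klein forms with Anosov holonomy}
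\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Margulis spacetime of signature $(k+1,k)$ with Anosov linear holonomy is the interior of a compact manifold with boundary. This was known for $k=1$. More generally, we prove tameness for affine actions in any representation of a semisimple group, provided the linear part is Anosov and the Margulis invariants lie uniformly in a half-space. The same method applies to quotients of an arbitrary algebraic homogeneous space $G/H$ under a sharpness condition. In real corank one it covers all noncyclic sharply embedded subgroups without torsion. The proofs derive semi-algebraic fundamental sets from a convex domain of discontinuity in a Satake compactification.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a torsion-free discrete group acting properly discontinuously on a homogeneous space~$Y$. A basic question is whether the manifold $\Gamma\backslash Y$ is \emph{tame}, i.e.\ diffeomorphic to the interior of a compact manifold with boundary. If $Y$ is a Riemannian symmetric space and $\Gamma$ acts through an Anosov representation, topological tameness was proved by Guichard, Kassel and Wienhard \cite{GKW} and by Kapovich and Leeb \cite{KL}. Much less is known when $Y$ has no invariant Riemannian metric.

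The classical case is that of affine space. Margulis \cite{Mar} discovered proper affine actions of free groups on~$\RR^3$, and Drumm and Goldman conjectured that the quotients are tame. For convex cocompact linear holonomy this was proved by Choi and Goldman \cite{CG} and by Danciger, Gu\'eritaud and Kassel \cite{DGK16}; see \cite{CDG} for the case with parabolics. In higher dimension there are now many proper affine actions \cite{AMS,Smi16,Smi22,DGK20,GT}. To our knowledge, tameness was available there only for examples that come with an explicit fundamental domain \cite{Smi14,BZ} or with a fibration over a real hyperbolic manifold \cite{DGK20}.

We first extend the tameness theorem of \cite{CG,DGK16} to all dimensions.

\begin{theorem}\label{thm:margulis}
Let $\Gamma$ be a torsion-free nonelementary word hyperbolic group acting properly discontinuously by affine transformations on $\RR^{2k+1}$, where $k\geq 1$. Suppose that the linear part takes values in $\SO_0(k+1,k)$ and is Anosov with respect to the stabilizer of a maximal isotropic subspace. Then $\Gamma\backslash\RR^{2k+1}$ is tame.
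\end{theorem}

This is a case of a result for arbitrary representations. In the whole paper, $G$ is the group of real points of a connected semisimple algebraic group, and $\Gamma$ is an infinite torsion-free group. We denote by $\theta$ a nonempty set of simple restricted roots, stable under the opposition involution. It defines opposite parabolic subgroups $P_\theta,P_\theta^-$, with intersection~$L_\theta$ (see Section~\ref{sec:background}).

Let $V$ be a finite-dimensional real algebraic representation of~$G$. Consider an affine action
\begin{equation}\label{eq:action}
\gamma\cdot y=\rho(\gamma)y+c(\gamma)\qquad(\gamma\in\Gamma,\ y\in V),
\end{equation}
where $\rho:\Gamma\to G$ is $P_\theta$-Anosov. For $\gamma\neq 1$, choose $g\in G$ sending $(P_\theta,P_\theta^-)$ to the pair of attracting and repelling flags of $\rho(\gamma)$. The \emph{Margulis invariant} $\Mar(\gamma)$ is the image of $g^{-1}c(\gamma)$ under the $L_\theta$-equivariant projection of $V$ onto the space $V^{L_\theta}$ of fixed vectors. We write $|\gamma|$ for the word length and $|\gamma|_\infty=\lim_n|\gamma^n|/n$.

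\begin{theorem}\label{thm:affine}
Suppose that the closed convex hull of $\{\Mar(\gamma)/|\gamma|_\infty\mid\gamma\neq1\}$ does not contain~$0$. Then the action \eqref{eq:action} is properly discontinuous and the complete affine manifold $\Gamma\backslash V$ is tame.
\end{theorem}

We next consider quotients of homogeneous spaces of~$G$, or Clifford--Klein forms. Let $\mu$ be the Cartan projection of~$G$. The \emph{limit cone} $\LL_S$ of a subgroup $S\subset G$ is the set of limits of sequences $t_n\mu(g_n)$ with $g_n\in S$ and $t_n\to0^+$. The action of a discrete subgroup $\Gamma$ on $G/H$ is \emph{sharp} \cite{KK} if $\LL_\Gamma\cap\LL_H=\{0\}$. Let $W_\theta$ be the group generated by the reflections in the simple roots outside~$\theta$.

\begin{theorem}\label{thm:CK}
Let $H$ be any Zariski closed subgroup of~$G$, and $\Gamma$ a torsion-free $P_\theta$-Anosov subgroup of~$G$. Suppose that
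\begin{equation}\label{eq:sharp}
\conv(W_\theta\cdot\LL_\Gamma)\cap\LL_H=\{0\}.
\end{equation}
Then $\Gamma$ acts properly discontinuously on $G/H$ and $\Gamma\backslash G/H$ is tame.
\end{theorem}

In two important cases \eqref{eq:sharp} is no stronger than sharpness. Following \cite{KT}, a finitely generated subgroup $\Gamma$ is \emph{sharply embedded} with respect to~$H$ if the distance from $\mu(\gamma)$ to $\mu(H)$ is at least $\epsilon|\gamma|-\epsilon^{-1}$ for some $\epsilon>0$ and all $\gamma\in\Gamma$.

\begin{corollary}\label{cor:CK}
Let $H\subset G$ be Zariski closed and $\Gamma\subset G$ torsion-free. Then $\Gamma\backslash G/H$ is tame in each of the following cases:
\begin{enumerate}
\item $\Gamma$ is Zariski dense, Anosov with respect to a minimal parabolic subgroup, and acts sharply on $G/H$;
\item $H$ is reductive, $\operatorname{rank}_\RR G-\operatorname{rank}_\RR H=1$, and $\Gamma$ is noncyclic and sharply embedded with respect to~$H$.
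\end{enumerate}
\end{corollary}

\begin{remarks}
\begin{enumerate}
\item The new assertion in these statements is tameness. That positivity of Margulis invariants implies properness is an idea of \cite{Mar}, developed in \cite{AMS,GLM,Smi16,Smi22,DGK20,GT}. Sharp actions are proper by the criterion of Benoist and Kobayashi, see \cite{KK}.
\item The closest predecessor of Theorem~\ref{thm:CK} is \cite{GGKW2}, which proves tameness for certain quotients of group manifolds and of a list of symmetric spaces, including the pseudo-Riemannian hyperbolic spaces. Here $H$ need not be symmetric, or even reductive. For $H$ maximal compact we recover the tameness theorem of \cite{GKW,KL}.
\item We do not treat non-Anosov holonomy. Outside the setting of Theorem~\ref{thm:margulis}, we do not treat proper actions that fail our convexity hypotheses. We also do not determine the diffeomorphism type of the quotients.
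\end{enumerate}
\end{remarks}

Our starting point is the mechanism of \cite{GKW}. Consider an Anosov subgroup of an orthogonal group acting on a Grassmannian. Discarding the subspaces orthogonal to a limit line makes the action proper. Discarding only those that contain a limit line leaves it cocompact. On a locus where the quadratic form has a sign these two bad sets agree, and semi-algebraic geometry then turns the compact quotient into a tameness statement.

In \cite{GKW,GGKW2} this locus is a compactification of~$Y$. We use instead a compact \emph{convex} subset $\oC$ of a Satake compactification, and obtain a convex, locally semi-algebraic, cocompact domain of discontinuity~$C$. Each point $y\in Y$ then selects a subset of $C$ of uniformly bounded size. It does so through a variational inequality in the affine case, and by minimizing a norm in the case of $G/H$. Because $C$ is convex, the selection can be tested locally. This produces a semi-algebraic fundamental set in~$Y$.

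Some other ideas are borrowed. Cocompact actions of Anosov groups on convex projective sets were constructed in \cite{DGK18,Zim}; we need the set to be locally semi-algebraic as well. Our variational inequality is modeled on the contracting vector fields of \cite{DGK16,DGK20}. Finite-sided Dirichlet domains in Riemannian symmetric spaces are studied in \cite{DR}.

\subsection*{Organization of the paper}
Section~\ref{sec:background} fixes notation and linearizes Anosov representations. Section~\ref{sec:criterion} reduces tameness to the existence of a suitable fundamental set. The domain $C$ is constructed in Section~\ref{sec:convex}. Theorems \ref{thm:margulis} and~\ref{thm:affine} are proved in Section~\ref{sec:affine}, and Theorem~\ref{thm:CK} and Corollary~\ref{cor:CK} in Section~\ref{sec:CK}.

\section{Background on Lie groups and Anosov representations}\label{sec:background}

\subsection{Cartan decomposition and parabolic subgroups}
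Let $G=K\exp(\overline{\aaa}^+)K$ be a Cartan decomposition, so that any $g\in G$ may be written $g=k_g\exp(\mu(g))\ell_g$ with $k_g,\ell_g\in K$ and $\mu(g)\in\overline{\aaa}^+$. Let $\Delta$ be the set of simple restricted roots and $W$ the restricted Weyl group.

Let $\uu_\theta\subset\g$ be the sum of the root spaces of the positive roots outside the span of $\Delta\smallsetminus\theta$, and $\uu_\theta^-$ the sum of the opposite root spaces. Their normalizers are $P_\theta$ and $P_\theta^-$. These are conjugate, since $\theta$ is stable under the opposition involution. We view $G/P_\theta$ as the set of conjugates of~$P_\theta$. A pair of such \emph{flags} is \emph{transverse} if it is conjugate to $(P_\theta,P_\theta^-)$.

\subsection{Anosov representations}
We use the following characterization of the Anosov representations of \cite{Lab,GW}, due to \cite{KLP}; see also \cite{BPS}.

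\begin{definition}\label{def:anosov}
A representation $\rho:\Gamma\to G$ of a finitely generated group is \emph{$P_\theta$-Anosov} if there exists $\epsilon>0$ such that $\alpha(\mu(\rho(\gamma)))\geq\epsilon|\gamma|-\epsilon^{-1}$ for all $\alpha\in\theta$ and $\gamma\in\Gamma$.
\end{definition}

\begin{fact}[\cite{KLP,BPS,GGKW1}]\label{fact:boundary}
If $\rho$ is $P_\theta$-Anosov, then $\Gamma$ is word hyperbolic and there is a continuous equivariant map $\xi:\partial_\infty\Gamma\to G/P_\theta$ sending distinct points to transverse flags. If $\gamma_n\to\eta\in\partial_\infty\Gamma$, then $k_{\rho(\gamma_n)}\cdot P_\theta\to\xi(\eta)$.
\end{fact}

We denote by $\gamma^+,\gamma^-\in\partial_\infty\Gamma$ the attracting and repelling points of $\gamma\neq1$. Their images under $\xi$ are the attracting and repelling flags of $\rho(\gamma)$. We shall use a standard property of hyperbolic groups: if $\gamma_n\to\eta$ and $\gamma_n^{-1}\to\eta'$ with $\eta\neq\eta'$, then $(\gamma_n^+,\gamma_n^-)\to(\eta,\eta')$ and $|\gamma_n|-|\gamma_n|_\infty$ is bounded.

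\subsection{Linearization}\label{sec:linear}
As in \cite{GW,GKW}, we pass to an orthogonal group. Let $d=\dim\uu_\theta$. The Killing form induces an invariant symmetric bilinear form $b_1$ on $\bigwedge^d\g$. Together with the Cartan involution, it induces a $K$-invariant Euclidean structure for which $\aaa$ acts symmetrically. Let $w^+$ and $w^-$ be unit vectors spanning $\bigwedge^d\uu_\theta$ and $\bigwedge^d\uu_\theta^-$. Then $b_1(w^+,w^-)=\pm1$, and $b_1(gw^+,g'w^+)\neq0$ if and only if the flags $g\cdot P_\theta$ and $g'\cdot P_\theta$ are transverse.

Let $E_1$ be the span of $G\cdot w^+$. It contains~$w^-$. The vectors $w^\pm$ have weights $\pm\chi$, where $\chi$ is the sum of the roots of~$\uu_\theta$ with multiplicities. The stabilizer of $\chi$ in $W$ is~$W_\theta$. Since $w^+$ generates $E_1$ under~$\uu_\theta^-$, the weight $\chi$ has multiplicity one in~$E_1$, and any other weight $\chi'$ satisfies
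\begin{equation}\label{eq:gap}
\chi-\chi'\geq\min_{\alpha\in\theta}\alpha\quad\text{on }\overline{\aaa}^+.
\end{equation}

For an even integer $m\geq2$, set $E=E_1^{\otimes m}$ and $b=b_1^{\otimes m}$. The operator norm of $g\in G$ on $E$ is
\[\|g\|=\|g^{-1}\|=e^{m\chi(\mu(g))}.\]
Let $\Pos\subset E$ be the convex cone generated by the vectors $w\otimes w$ with $w\in E_1^{\otimes m/2}$. It is a cone of positive semidefinite matrices, it is $G$-invariant, and
\[b\geq0\quad\text{on }\Pos\times\Pos.\]
Its projectivization $\PP(\Pos)$ is a Satake compactification for a special linear group. We identify it with the compact convex set of elements of trace one.

Let $\rho$ be $P_\theta$-Anosov. We write $\gamma$ for the action of $\rho(\gamma)$ on~$E$. If $\xi(\eta)=k\cdot P_\theta$ with $k\in K$, set $\lambda(\eta)=(kw^+)^{\otimes m}\in\Pos$. The set
\[\Lambda=\lambda(\partial_\infty\Gamma)\subset\PP(\Pos)\]
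is compact, $\Gamma$-invariant, and consists of extreme points. By transversality,
\begin{equation}\label{eq:transverse}
b(\lambda(\eta),\lambda(\eta'))>0\iff\eta\neq\eta'.
\end{equation}

\begin{lemma}\label{lem:limit}
If $\gamma_n\to\eta$ and $\gamma_n^{-1}\to\eta'$, then $\|\gamma_n\|\to\infty$, and the operators $\gamma_n/\|\gamma_n\|$ converge to $x\mapsto b(x,\lambda(\eta'))\,\lambda(\eta)$.
\end{lemma}

\begin{proof}
Write $\rho(\gamma_n)=k_na_n\ell_n\in K\exp(\overline{\aaa}^+)K$ and $e^\pm=(w^\pm)^{\otimes m}$. By \eqref{eq:gap} and Definition~\ref{def:anosov}, we have $\|a_n\|\to\infty$, and $a_n/\|a_n\|$ converges to $x\mapsto b(x,e^-)e^+$. Fact~\ref{fact:boundary}, applied to $\gamma_n$ and $\gamma_n^{-1}$, gives $k_ne^+\to\lambda(\eta)$ and $\ell_n^{-1}e^-\to\lambda(\eta')$.
\end{proof}

\section{Semi-algebraic fundamental sets}\label{sec:criterion}

In this section $Y$ is a smooth submanifold of some $\RR^n$ which is a semi-algebraic set, and $\Gamma$ acts on $Y$ by semi-algebraic diffeomorphisms. We refer to \cite{BCR} for semi-algebraic geometry, and use the Tarski--Seidenberg theorem freely.

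\begin{definition}
A closed semi-algebraic subset $\D$ of $Y$ is a \emph{fundamental set of finite type} if its $\Gamma$-translates form a locally finite cover of~$Y$, and $\gamma\D\cap\D\neq\emptyset$ for only finitely many $\gamma\in\Gamma$.
\end{definition}

The following is a variant of \cite[Prop.\,6.1]{GGKW2}, the tameness criterion used in \cite{GKW}. It requires no compactification of~$Y$.

\begin{proposition}\label{prop:criterion}
If $Y$ contains a fundamental set of finite type, then $\Gamma$ acts properly discontinuously on $Y$ and $\Gamma\backslash Y$ is tame.
\end{proposition}

\begin{proof}
Let $S$ be the finite set of $\gamma$ such that $\gamma\D$ meets~$\D$. Any compact set lies in finitely many translates of~$\D$, so the action is properly discontinuous. It is free because $\Gamma$ is torsion-free.

Let $U$ be the interior of $S\cdot\D$ in~$Y$. It is semi-algebraic and meets only finitely many of its translates. It contains~$\D$, because the union of the translates of $\D$ disjoint from $\D$ is closed.

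Any open semi-algebraic subset $O$ of $\RR^n$ is a finite union $\bigcup_i\bigcap_j\{f_{ij}>0\}$, where the $f_{ij}$ are polynomials \cite[Th.\,2.7.2]{BCR}. The function $\psi_O=\sum_i\prod_j\max(f_{ij},0)^3$ is then $C^2$, semi-algebraic, and positive exactly on~$O$. Write $U=Y\cap O$ and $Y=\overline{Y}\cap O'$ with $O,O'$ open and semi-algebraic. The function $f(y)=\|y\|^2+1/\psi_{O'}(y)$ is proper on~$Y$. Set
\[h(y)=\frac{\sum_{\gamma}\psi_O(\gamma y)f(\gamma y)}{\sum_\gamma\psi_O(\gamma y)}.\]
On $U$ only finitely many terms are nonzero. Thus $h$ is a $\Gamma$-invariant $C^2$ function which is semi-algebraic on~$U$. It is proper on $\Gamma\backslash Y$, since $h(y)\geq\min_\gamma f(\gamma y)$.

The critical set of $h|_U$ is semi-algebraic. It is therefore a finite union of connected submanifolds \cite[Prop.\,2.9.10]{BCR}, on each of which $h$ is constant. Hence $h$ has finitely many critical values. Approximating $h$ in the fine $C^1$ topology, we get a smooth proper function on $\Gamma\backslash Y$, bounded below, with compact critical set. Its normalized gradient flow shows that $\Gamma\backslash Y$ is a compact sublevel set with an open collar attached.
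\end{proof}

\section{A convex domain of discontinuity}\label{sec:convex}

We fix a $P_\theta$-Anosov representation $\rho$ and an even integer $m\geq2$, and keep the notation of Section~\ref{sec:linear}. The goal of this section is the following.

\begin{proposition}\label{prop:convex}
There is a compact convex $\Gamma$-invariant set $\oC\subset\PP(\Pos)$ containing~$\Lambda$ such that $C=\oC\smallsetminus\Lambda$ has the following properties.
\begin{enumerate}
\item\label{item:pos} The set $C$ is nonempty and convex, and $b>0$ on $C\times\oC$.
\item\label{item:cocompact} The action of $\Gamma$ on $C$ is properly discontinuous. There is a compact semi-algebraic set $D\subset C$ with $\Gamma\cdot D=C$. There is also a continuous semi-algebraic function $\psi\geq0$ on $\PP(\Pos)$ which vanishes on $C\smallsetminus D$ and whose $\Gamma$-translates have no common zero in~$C$.
\item\label{item:distance} Represent the points of $C$ by vectors $x\in\Pos$ with $b(x,x)=1$. Then there exists $A\geq1$ such that
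\[A^{-1}\|\gamma\|\leq b(\gamma u,u')\leq A\|\gamma\|\qquad\text{for all }\gamma\in\Gamma\text{ and }u,u'\in D.\]
\end{enumerate}
\end{proposition}

We first treat the convex hull of~$\Lambda$, and then thicken it to make it locally semi-algebraic.

\subsection{Proper discontinuity}
Consider the $\Gamma$-invariant open subset
\[\OOO=\{x\in\PP(\Pos)\mid b(x,\lambda(\eta))>0\ \ \forall\eta\in\partial_\infty\Gamma\}\]
of $\PP(\Pos)$. It is disjoint from~$\Lambda$ by \eqref{eq:transverse}.

\begin{lemma}\label{lem:proper}
Let $Q\subset\OOO$ be compact. Any neighborhood of $\Lambda$ contains $\gamma Q$ for all but finitely many~$\gamma$. In particular, $\Gamma$ acts properly discontinuously on~$\OOO$. Moreover, $\|\gamma x\|\to\infty$ as $\gamma\to\infty$, for any vector $x$ representing a point of~$\OOO$.
\end{lemma}

\begin{proof}
Any sequence going to infinity in $\Gamma$ has a subsequence as in Lemma~\ref{lem:limit}. The limit operator has image $\RR\lambda(\eta)$ and vanishes at no point of~$Q$.
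\end{proof}

Let $C_0=\conv(\Lambda)\smallsetminus\Lambda$. A point of $C_0$ is a positive combination of at least two distinct points of~$\Lambda$. By \eqref{eq:transverse},
\begin{equation}\label{eq:C0}
b>0\quad\text{on }C_0\times\conv(\Lambda).
\end{equation}
In particular $C_0=\conv(\Lambda)\cap\OOO$. This is the coincidence of the two bad sets described in the introduction.

\subsection{Compactness}
The next lemma is a simple instance of the expansion argument of \cite[\S\,4.3]{GKW}, which goes back to Sullivan and to Kapovich, Leeb and Porti.

\begin{lemma}\label{lem:cocompact}
There is a compact set $D_0\subset C_0$ with $\Gamma\cdot D_0=C_0$.
\end{lemma}

\begin{proof}
Let $D_0$ be the set of $x\in\conv(\Lambda)$ such that $\|x\|\leq\|\gamma x\|$ for all~$\gamma$. It is compact, and it meets every orbit in $C_0$ by Lemma~\ref{lem:proper}. We check that it contains no point $\lambda(\eta)$.

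Choose $\eta'\neq\eta$, and let $\gamma_n$ tend to $\eta$ along a geodesic line from $\eta'$ to~$\eta$. Up to extracting, $\gamma_n^{-1}$ converges, and $(\gamma_n^{-1}\eta,\gamma_n^{-1}\eta')$ converges to a pair of distinct points. In the identity
\[b(\lambda(\eta),\lambda(\eta'))=\|\gamma_n^{-1}\lambda(\eta)\|\,\|\gamma_n^{-1}\lambda(\eta')\|\;b\big(\lambda(\gamma_n^{-1}\eta),\lambda(\gamma_n^{-1}\eta')\big),\]
the last factor thus has a positive limit. The middle factor tends to infinity by Lemma~\ref{lem:limit} and \eqref{eq:transverse}. Hence $\|\gamma_n^{-1}\lambda(\eta)\|\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:convex}}
Let $N\subset\OOO$ be a compact semi-algebraic neighborhood of $D_0$ in $\PP(\Pos)$, with interior~$N^\circ$. Since $b>0$ on $N\times\Lambda$, Lemma~\ref{lem:proper} gives $b>0$ on $N\times\gamma N$ for all but finitely many~$\gamma$. By \eqref{eq:C0}, we may shrink $N$ so that this holds for all~$\gamma$.

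The compact set $F=N\smallsetminus\Gamma\cdot N^\circ$ is disjoint from $\conv(\Lambda)$. By separation and compactness, there are linear forms $\phi_1,\dots,\phi_p$ on~$E$, positive on $\conv(\Lambda)$, such that at each point of $F$ one of them is negative. Set
\[\oC=\{x\in\PP(\Pos)\mid\phi_i(\gamma x)\geq0\ \ \forall i,\ \forall\gamma\in\Gamma\}.\]
This set is compact, convex and invariant. It contains $\conv(\Lambda)$ and avoids $\Gamma\cdot F$. As $\Lambda$ consists of extreme points, $C=\oC\smallsetminus\Lambda$ is convex.

We have $C\cap\Gamma\cdot N=C\cap\Gamma\cdot N^\circ$. This subset of $C$ is open and nonempty, and it is closed by Lemma~\ref{lem:proper}. Since $C$ is connected, $C\subset\Gamma\cdot N^\circ\subset\OOO$. This proves \eqref{item:pos} and proper discontinuity.

Let $D=\oC\cap N$, so that $\Gamma\cdot D=C$. By Lemma~\ref{lem:proper}, all but finitely many of the inequalities defining $\oC$ hold everywhere on~$N$. Therefore $D$ is semi-algebraic. Taking for $\psi$ the distance to $\PP(\Pos)\smallsetminus N^\circ$, we obtain \eqref{item:cocompact}.

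The upper bound in \eqref{item:distance} is clear. Suppose that $b(\gamma_nu_n,u_n')/\|\gamma_n\|\to0$, with $u_n\to u$ and $u_n'\to u'$ in~$D$. By \eqref{item:pos}, we have $\gamma_n\to\infty$. By Lemma~\ref{lem:limit}, a subsequence of these ratios converges to a number $b(u,\lambda(\eta'))\,b(\lambda(\eta),u')$. This number is positive by \eqref{item:pos}, a contradiction. \qed

\section{Tameness: the case of affine spaces}\label{sec:affine}

By Proposition~\ref{prop:criterion}, Theorem~\ref{thm:affine} is a consequence of the following.

\begin{proposition}\label{prop:affine}
In the setting of Theorem~\ref{thm:affine}, the space $V$ contains a fundamental set of finite type.
\end{proposition}

In Section~\ref{sec:skew} we encode the Margulis invariants by skew-symmetric forms on~$E$. In Section~\ref{sec:monotone} we turn the hypothesis into a monotonicity property on~$C$. The fundamental set is constructed in Section~\ref{sec:centers}.

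\subsection{Skew-symmetric forms}\label{sec:skew}

\begin{lemma}\label{lem:skew}
For some even~$m$, there exist $\kappa>0$ and a $G$-equivariant linear map $v\mapsto\omega_v$ from $V$ to the skew-symmetric bilinear forms on $E=E_1^{\otimes m}$ such that
\begin{equation}\label{eq:periodic}
\frac{\omega_{c(\gamma)}(\lambda(\gamma^+),\lambda(\gamma^-))}{b(\lambda(\gamma^+),\lambda(\gamma^-))}\geq\kappa\,|\gamma|_\infty\qquad\text{for all }\gamma\neq1.
\end{equation}
\end{lemma}

\begin{proof}
By hypothesis and separation, there exist $\kappa>0$ and an $L_\theta$-invariant linear form $\ell$ on $V$ with $\ell(\Mar(\gamma))\geq\kappa|\gamma|_\infty$ for all $\gamma\neq1$.

The tensor $p_0=w^+\otimes w^-/b_1(w^+,w^-)$ has stabilizer~$L_\theta$. Its orbit under the complexification of $G$ is the set of tensors $w\otimes w'$ with $b_1(w,w')=1$, where $w,w'$ lie in the affine cone over the complex flag variety. This orbit is Zariski closed. For $v\in V$, the formula $f_v(gp_0)=\ell(g^{-1}v)$ defines a regular function on it, since $L_\theta$ is Zariski dense in its complexification. Thus $f_v$ is the restriction of a polynomial on $E_1\otimes E_1$, which we may take to be real.

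The linear form $b_1$ equals $1$ on the orbit. We may therefore take all these polynomials homogeneous of the same even degree $m\geq 2$. By complete reducibility, we may take them to depend linearly and equivariantly on~$v$. Polarizing, we get bilinear forms $B_v$ on~$E$, linear and equivariant in~$v$, such that
\[\frac{B_v(\lambda(\eta),\lambda(\eta'))}{b(\lambda(\eta),\lambda(\eta'))}=\ell(g^{-1}v)\quad\text{whenever }(\xi(\eta),\xi(\eta'))=g\cdot(P_\theta,P_\theta^-).\]
Denote this ratio by $f_v(\eta,\eta')$. Then $f_{c(\gamma)}(\gamma^+,\gamma^-)=\ell(\Mar(\gamma))$. Since $c(\gamma^{-1})=-\rho(\gamma)^{-1}c(\gamma)$ and $\gamma$ fixes $\gamma^\pm$, we also have $f_{c(\gamma)}(\gamma^-,\gamma^+)=-\ell(\Mar(\gamma^{-1}))$. Set $\omega_v(x,x')=B_v(x,x')-B_v(x',x)$. The left-hand side of \eqref{eq:periodic} is then $\ell(\Mar(\gamma))+\ell(\Mar(\gamma^{-1}))$.
\end{proof}

\subsection{Coarse monotonicity}\label{sec:monotone}
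Apply Proposition~\ref{prop:convex} with the integer $m$ of Lemma~\ref{lem:skew}. As in that proposition, we normalize points of $C$ by $b(x,x)=1$. Set
\[\oC^{(2)}=\{(x,x')\in\oC\times\oC\mid b(x,x')>0\},\qquad\Phi_v(x,x')=\frac{\omega_v(x,x')}{b(x,x')}.\]
The function $\Phi_v$ is continuous and antisymmetric on $\oC^{(2)}$. It is linear in~$v$, and $\Phi_{\rho(\gamma)v}(\gamma x,\gamma x')=\Phi_v(x,x')$. For any compact $Q\subset C$, the sets $Q\times\oC$ and $\oC\times Q$ are compact subsets of $\oC^{(2)}$.

Define $\sigma:C\to V$ by
\[\sigma(x)=\frac{\sum_\gamma\psi(\gamma^{-1}x)\,c(\gamma)}{\sum_\gamma\psi(\gamma^{-1}x)}.\]
This map is continuous, equivariant for the affine action, and semi-algebraic on~$D$. The function
\[q(x,x')=\Phi_{\sigma(x)-\sigma(x')}(x,x')\]
on $C\times C$ is then $\Gamma$-invariant.

\begin{lemma}\label{lem:monotone}
We have $q(x,x')\to+\infty$ as $b(x,x')\to+\infty$.
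\end{lemma}

\begin{proof}
Otherwise, there are a compact set $Q\subset C$, points $u_n,u_n'\in Q$ and elements $\gamma_n\to\infty$ such that $q(\gamma_nu_n,u_n')$ is bounded from above. Up to extracting, $\gamma_n\to\eta$ and $\gamma_n^{-1}\to\eta'$. We may assume $\eta\neq\eta'$. Indeed, this is automatic if $\Gamma$ is cyclic. If not, choose $f\in\Gamma$ with $f^{-1}\eta'\neq\eta$, replace $(\gamma_n,u_n)$ by $(\gamma_nf,f^{-1}u_n)$, and enlarge~$Q$.

Since $\sigma(\gamma_nu_n)=c(\gamma_n)+\rho(\gamma_n)\sigma(u_n)$, we have
\[q(\gamma_nu_n,u_n')=\Phi_{c(\gamma_n)}(\gamma_nu_n,u_n')+\Phi_{\sigma(u_n)}(u_n,\gamma_n^{-1}u_n')-\Phi_{\sigma(u_n')}(\gamma_nu_n,u_n'),\]
and the last two terms are bounded. Set $\lambda_n^\pm=\lambda(\gamma_n^\pm)$, so that $(\lambda_n^+,\lambda_n^-)\to(\lambda(\eta),\lambda(\eta'))$. By \eqref{eq:periodic},
\[\Phi_{c(\gamma_n)}(\lambda_n^+,\lambda_n^-)\geq\kappa|\gamma_n|-O(1).\]
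To reach a contradiction, it is enough to prove that
\begin{equation}\label{eq:sublinear}
\Phi_{c(\gamma_n)}(\gamma_nu_n,u_n')-\Phi_{c(\gamma_n)}(\lambda_n^+,\lambda_n^-)=o(|\gamma_n|).
\end{equation}

Write $\gamma_n=s_1\cdots s_r$ as a word of length $r=|\gamma_n|$ in the generators. Set $g_j=s_1\cdots s_{j-1}$ and $h_j=s_j\cdots s_r$; all of these depend on~$n$. We have $c(\gamma_n)=\sum_j\rho(g_j)c(s_j)$, and $g_j^{-1}\lambda_n^+=h_j\lambda_n^+$ in $\PP(\Pos)$. Hence the left-hand side of \eqref{eq:sublinear} equals $\sum_{j=1}^r\delta_{n,j}$, where
\[\delta_{n,j}=\Phi_{c(s_j)}(h_ju_n,\,g_j^{-1}u_n')-\Phi_{c(s_j)}(h_j\lambda_n^+,\,g_j^{-1}\lambda_n^-).\]
The vectors $c(s_j)$ range over a finite set. Consider any choice of indices $j=j(n)$ along a subsequence. Up to extracting, one of two cases occurs.

\emph{Case 1: $j$ or $r-j$ is bounded.} The first pair in $\delta_{n,j}$ then lies in $\oC\times Q'$ or in $Q'\times\oC$, for a fixed compact set $Q'\subset C$. The second pair is the image of $(\lambda_n^+,\lambda_n^-)$ under $g_j^{-1}$, and also under~$h_j$, and one of these two elements is bounded. Both pairs thus remain in a compact subset of $\oC^{(2)}$, and $\delta_{n,j}$ is bounded.

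\emph{Case 2: $j\to\infty$ and $r-j\to\infty$.} Then $g_j\to\eta$ and $h_j^{-1}\to\eta'$. We may assume that $h_j\to\zeta$ and $g_j^{-1}\to\zeta'$. These points are distinct, because a geodesic from $g_j^{-1}$ to $h_j$ passes through the identity. The points $u_n$ and $\lambda_n^+$ stay away from the hyperplane $\lambda(\eta')^\perp$, and the points $u_n'$ and $\lambda_n^-$ stay away from $\lambda(\eta)^\perp$. By Lemma~\ref{lem:limit}, both pairs converge to $(\lambda(\zeta),\lambda(\zeta'))\in\oC^{(2)}$. Hence $\delta_{n,j}\to0$.

It follows that the $\delta_{n,j}$ are uniformly bounded, and tend uniformly to $0$ as $\min(j,r-j)\to\infty$. This proves \eqref{eq:sublinear}.
\end{proof}

\subsection{Centers}\label{sec:centers}

\begin{definition}
A point $x\in C$ is a \emph{center} of $y\in V$ if
\begin{equation}\label{eq:center}
\omega_{y-\sigma(x)}(x,x')\geq0\qquad\text{for all }x'\in C.
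\end{equation}
\end{definition}

If $x$ is a center of~$y$, then $\gamma x$ is a center of $\gamma\cdot y$. Existence will come from the following consequence of Brouwer's fixed point theorem.

\begin{fact}[{\cite[Lem.\,3.1]{HS}}]\label{fact:HS}
Let $Q$ be a nonempty compact convex subset of $E$ and $T:Q\to E^*$ a continuous map. Then there exists $x\in Q$ such that $T(x)(x'-x)\geq0$ for all $x'\in Q$.
\end{fact}

\begin{lemma}\label{lem:centers}
\begin{enumerate}
\item\label{item:exist} Every point of $V$ has a center.
\item\label{item:bounded} The centers of the points of a bounded subset of $V$ lie in a compact subset of~$C$.
\item\label{item:unique} There exists $R$ such that $b(x,x')\leq R$ whenever $x$ and $x'$ are centers of the same point.
\end{enumerate}
\end{lemma}

\begin{proof}
By antisymmetry, for all $y\in V$ and $x,x'\in C$,
\begin{equation}\label{eq:cancel}
\Phi_{y-\sigma(x)}(x,x')+\Phi_{y-\sigma(x')}(x',x)=-q(x,x').
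\end{equation}
The right-hand side does not depend on~$y$. Two centers of the same point thus satisfy $q(x,x')\leq0$, and \eqref{item:unique} follows from Lemma~\ref{lem:monotone}.

Fix $x_0\in D$ and a bounded set $B\subset V$. Suppose that $y\in B$ and $x\in C$ satisfy the single inequality $\omega_{y-\sigma(x)}(x,x_0)\geq0$. By \eqref{eq:cancel},
\[q(x,x_0)\leq-\Phi_{y-\sigma(x_0)}(x_0,x).\]
The right-hand side is bounded in terms of~$B$, as $\{x_0\}\times\oC$ is compact in $\oC^{(2)}$. By Lemma~\ref{lem:monotone}, so is $b(x,x_0)$. By Proposition~\ref{prop:convex}.\eqref{item:distance}, the point $x$ lies in a compact set $Q_B\subset C$ depending only on~$B$. This proves \eqref{item:bounded}.

Now fix~$y$. Taking convex hulls of finite unions of translates of~$D$, write $C$ as an increasing union of compact convex sets $Q_n\ni x_0$. View them in the hyperplane of elements of trace one. Apply Fact~\ref{fact:HS} to $T(x)=\omega_{y-\sigma(x)}(x,\cdot)$, which satisfies $T(x)(x)=0$. We get points $x_n\in Q_n$ for which the inequality \eqref{eq:center} holds for all $x'\in Q_n$. They lie in $Q_{\{y\}}$, and any accumulation point is a center of~$y$.
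\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:affine}]
Let $\D$ be the set of points of $V$ that have a center in~$D$. It is closed, since $D$ is compact. Its translates cover $V$ by Lemma~\ref{lem:centers}.\eqref{item:exist}, and the cover is locally finite by Lemma~\ref{lem:centers}.\eqref{item:bounded}. If $\gamma\D$ meets~$\D$, then $\|\gamma\|\leq AR$ by Lemma~\ref{lem:centers}.\eqref{item:unique} and Proposition~\ref{prop:convex}.\eqref{item:distance}. This leaves finitely many possibilities for~$\gamma$.

It remains to see that $\D$ is semi-algebraic. Let $D'$ be a finite union of translates of $D$ which is a neighborhood of $D$ in~$C$. For $x\in D$ and $x'\in C$, the vector $x+tx'$ represents a point of $D'$ for small $t>0$, because $C$ is convex. Moreover, $\omega_v(x,x+tx')=t\,\omega_v(x,x')$. Therefore
\[\D=\{y\in V\mid\exists x\in D\ \ \forall x'\in D'\quad\omega_{y-\sigma(x)}(x,x')\geq0\}.\]
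The sets $D,D'$ and the map $\sigma|_D$ are semi-algebraic, hence so is~$\D$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:margulis}}
Take $G=\SO(k+1,k)$ and $V=\RR^{2k+1}$, and let $P_\theta$ be the stabilizer of a maximal isotropic subspace. Then $L_\theta\simeq\mathrm{GL}_k(\RR)$, and $V^{L_\theta}$ is the line orthogonal to two transverse maximal isotropic subspaces. Thus $\Mar$ is the classical real-valued Margulis invariant.

By the main theorem of Ghosh and Treib \cite{GT}, which extends \cite{GLM}, a proper action with such a linear part is affine Anosov. In particular, there is a nowhere vanishing continuous function on the compact connected flow space of $\Gamma$ whose integral along the periodic orbit associated with $\gamma$ is $\Mar(\gamma)$. The period of this orbit is comparable to $|\gamma|_\infty$. Hence the numbers $\Mar(\gamma)/|\gamma|_\infty$ have constant sign and are bounded away from~$0$, and Theorem~\ref{thm:affine} applies. \qed

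\section{Tameness: the case of Clifford--Klein forms}\label{sec:CK}

By Chevalley's theorem, $Y=G/H$ is a $G$-orbit in the projective space of an algebraic representation. It is therefore a semi-algebraic manifold as in Section~\ref{sec:criterion}. Theorem~\ref{thm:CK} is a consequence of Proposition~\ref{prop:criterion} and of the following.

\begin{proposition}\label{prop:CK}
In the setting of Theorem~\ref{thm:CK}, there exist a continuous semi-algebraic function $\Psi:Y\to\RR_{>0}$ and a finite set $S\subset\Gamma$ such that
\[\D=\{y\in Y\mid\Psi(y)\leq\Psi(s^{-1}y)\ \ \forall s\in S\}\]
is a fundamental set of finite type.
\end{proposition}

We apply Proposition~\ref{prop:convex} with $m=2$, and again normalize points of $C$ by $b(x,x)=1$.

\subsection{A function separating $\Gamma$ from $H$}

\begin{lemma}\label{lem:nu}
There is a continuous semi-algebraic function $\nu:G\to\RR_{>0}$ such that:
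\begin{enumerate}
\item $\nu(gg')\leq\nu(g)\,\nu(g')$ for all $g,g'\in G$;
\item $\nu(\gamma)/\|\gamma\|\to0$ as $\gamma\to\infty$ in~$\Gamma$;
\item $\|h\|/\nu(h)\to0$ as $h\to\infty$ in~$H$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a rational linear combination $\phi$ of restricted roots, set $\phi^+(a)=\max_{w\in W}\phi(wa)$. On $\overline{\aaa}^+$ this is the dominant $W$-conjugate of~$\phi$. A positive multiple of it is the highest restricted weight of an irreducible algebraic representation of~$G$ \cite{Tits}. Thus $g\mapsto e^{\phi^+(\mu(g))}$ is a rational power of an operator norm. It is continuous, semi-algebraic and submultiplicative.

By Definition~\ref{def:anosov}, the roots in $\theta$ are positive on $\LL_\Gamma\smallsetminus\{0\}$. For $a$ in this set, we have $\chi(wa)=\chi(a)>0$ if $w\in W_\theta$, and \eqref{eq:gap} gives $\chi(wa)<\chi(a)$ if $w\notin W_\theta$. In particular, the cone $\mathcal{C}=\conv(W_\theta\cdot\LL_\Gamma)$ is closed, and $\chi>0$ on $\mathcal{C}\smallsetminus\{0\}$.

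Let $a_0\in\LL_H\smallsetminus\{0\}$. By \eqref{eq:sharp}, there is a rational linear form $\ell$ which is positive at $a_0$ and negative on $\mathcal{C}\smallsetminus\{0\}$. Set $\phi=2\chi+t\ell$ with $t>0$ rational. Then $\phi^+(a_0)>2\chi(a_0)$. For $a\in\LL_\Gamma\smallsetminus\{0\}$, we have $\phi(wa)<2\chi(a)$ if $w\in W_\theta$. The same holds for $w\notin W_\theta$ if $t$ is small enough, uniformly in $a$ by compactness. Thus $\phi^+<2\chi$ on $\LL_\Gamma\smallsetminus\{0\}$.

By compactness again, there are finitely many such forms $\phi_i$ for which the function $\varphi=\max(0,\max_i\phi_i^+)$ satisfies
\[\varphi<2\chi\ \text{ on }\LL_\Gamma\smallsetminus\{0\},\qquad\varphi>2\chi\ \text{ on }\LL_H\smallsetminus\{0\}.\]
The function $\varphi$ is continuous and positively homogeneous, and $\|g\|=e^{2\chi(\mu(g))}$. Hence $\nu(g)=e^{\varphi(\mu(g))}$ has the required properties.
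\end{proof}

\subsection{A family of norms}
For $y=gH\in Y$ and $u\in E$, set
\[\|u\|_y=\sup_{h\in H}\frac{\|(gh)^{-1}u\|}{\nu(gh)},\qquad\Psi(y)=\min_{u\in D}\|u\|_y.\]
By Lemma~\ref{lem:nu}, the ratio tends to $0$ as $h\to\infty$, uniformly for $(g,u)$ in a compact set. Hence $\|\cdot\|_y$ is a norm on $E$ depending continuously on~$y$. The function $\Psi$ is positive, continuous and semi-algebraic. Submultiplicativity of $\nu$ gives
\begin{equation}\label{eq:quasi}
\|\gamma u\|_{\gamma y}\leq\nu(\gamma^{-1})\,\|u\|_y.
\end{equation}

\begin{lemma}\label{lem:Psi-proper}
We have $\Psi(\gamma^{-1}y)\to\infty$ as $\gamma\to\infty$, uniformly for $y$ in a compact set.
\end{lemma}

\begin{proof}
For $y=gH$ and $u\in D$, we have
\[\|u\|_{\gamma^{-1}y}\geq\frac{\|g^{-1}\gamma u\|}{\nu(\gamma^{-1}g)}\geq\frac{\|\gamma u\|}{\|g\|\,\nu(g)\,\nu(\gamma^{-1})}.\]
By Proposition~\ref{prop:convex}.\eqref{item:distance}, $\|\gamma u\|$ is at least a constant multiple of $\|\gamma\|=\|\gamma^{-1}\|$. We conclude by Lemma~\ref{lem:nu}.
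\end{proof}

The convexity of $C$ enters through the next lemma.

\begin{lemma}\label{lem:midpoint}
There exist a finite set $S\subset\Gamma$ and $R>0$ with the following property. For any $y\in Y$ and any $\gamma\in\Gamma$ with $\|\gamma\|\geq R$, there exists $s\in S$ such that
\[\Psi(s^{-1}y)\leq\tfrac14\big(\Psi(y)+\Psi(\gamma^{-1}y)\big).\]
\end{lemma}

\begin{proof}
Let $A$ be as in Proposition~\ref{prop:convex}.\eqref{item:distance}. Choose $T\geq1$ such that $A\,\nu(s)\leq\|s\|/4$ for all $s\in\Gamma$ with $\|s\|\geq T$. Set
\[S=\{s\in\Gamma\mid\|s\|\leq A^2T\},\qquad R=A^2T^2.\]

Let $\|\gamma\|\geq R$, and choose $u,u'\in D$ with $\Psi(y)=\|u\|_y$ and $\Psi(\gamma^{-1}y)=\|u'\|_{\gamma^{-1}y}$. The segment from $u$ to $\gamma u'$ lies in~$C$. We have $b(u,u)=1$ and $b(u,\gamma u')\geq AT$. Hence the segment contains a point
\[z=tu+t'\gamma u'\quad\text{with}\quad t,t'\geq0,\quad b(z,z)=1,\quad b(u,z)=AT.\]
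Write $z=su''$ with $s\in\Gamma$ and $u''\in D$. Then $T\leq\|s\|\leq A^2T$, so that $s\in S$. Moreover, $\|\gamma^{-1}s\|\geq\|\gamma\|/\|s\|\geq T$.

From $1=t\,b(u,z)+t'\,b(\gamma u',z)$ we get $t\leq A/\|s\|$ and $t'\leq A/\|\gamma^{-1}s\|$. The triangle inequality and \eqref{eq:quasi} now give
\begin{align*}
\Psi(s^{-1}y)\leq\|s^{-1}z\|_{s^{-1}y}&\leq t\,\nu(s)\,\|u\|_y+t'\,\nu(\gamma^{-1}s)\,\|u'\|_{\gamma^{-1}y}\\
&\leq\tfrac14\Psi(y)+\tfrac14\Psi(\gamma^{-1}y).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:CK}]
Take $S$ and $R$ as in Lemma~\ref{lem:midpoint}. The set $\D$ is closed and semi-algebraic. Its translates cover~$Y$, since $\Psi$ attains a minimum on each orbit by Lemma~\ref{lem:Psi-proper}. By Lemma~\ref{lem:midpoint},
\begin{equation}\label{eq:three}
\Psi(\gamma^{-1}y)\geq3\,\Psi(y)\qquad\text{for }y\in\D\text{ and }\|\gamma\|\geq R.
\end{equation}
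Suppose that $y\in\gamma\D$ with $\|\gamma\|\geq R$. Applying \eqref{eq:three} to $\gamma^{-1}y$ and $\gamma^{-1}$, we get $\Psi(\gamma^{-1}y)\leq\Psi(y)/3$. By Lemma~\ref{lem:Psi-proper}, this shows that the cover is locally finite. By \eqref{eq:three}, it also shows that $y\notin\D$. Thus $\gamma\D$ meets $\D$ only if $\|\gamma\|<R$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:CK}}
In case~(1), we have $\theta=\Delta$ and $W_\theta$ is trivial. The limit cone of a Zariski dense subgroup is convex \cite{Ben}, so \eqref{eq:sharp} is equivalent to sharpness.

In case~(2), the set $\mu(H)$ is at finite Hausdorff distance from $\LL_H=\overline{\aaa}^+\cap W\cdot\mathfrak{b}$, for a hyperplane $\mathfrak{b}$ of~$\aaa$. The group $\Gamma$ acts properly discontinuously on $G/H$, and is neither a torsion group nor virtually cyclic. By \cite[Th.\,1.2]{Kas}, all but finitely many of the vectors $\mu(\gamma)$ then lie in a single component $\mathcal{U}$ of $\aaa\smallsetminus W\cdot\mathfrak{b}$. This component is an open convex cone. By sharpness, it contains $\LL_\Gamma\smallsetminus\{0\}$.

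Let $\theta$ be the set of simple roots that are positive on $\LL_\Gamma\smallsetminus\{0\}$. It is stable under the opposition involution, because $\LL_\Gamma$ is. The reflection in a simple root outside $\theta$ fixes a point of~$\mathcal{U}$, and so preserves~$\mathcal{U}$. Hence $W_\theta$ preserves~$\mathcal{U}$, and \eqref{eq:sharp} holds. The set $\theta$ is nonempty, since otherwise $\mathcal{U}$ would contain the barycenter $0$ of a $W$-orbit.

Finally, $\|\mu(\gamma)\|$ grows linearly in $|\gamma|$, because $\Gamma$ is sharply embedded. So does $\alpha(\mu(\gamma))$ for each $\alpha\in\theta$. Thus $\Gamma$ is $P_\theta$-Anosov and Theorem~\ref{thm:CK} applies. \qed

\begin{thebibliography}{GGKW2}

\bibitem[AMS]{AMS} H. Abels, G. A. Margulis, G. A. Soifer, \emph{On the Zariski closure of the linear part of a properly discontinuous group of affine transformations}, J. Differential Geom. 60 (2002).

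\bibitem[Ben]{Ben} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).

\bibitem[BPS]{BPS} J. Bochi, R. Potrie, A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BZ]{BZ} J.-P. Burelle, N. \v{Z}ager Korenjak, \emph{Proper affine deformations of positive representations}, preprint, 2024.

\bibitem[CDG]{CDG} S. Choi, T. Drumm, W. Goldman, \emph{Tameness of Margulis space-times with parabolics}, Forum Math. 34 (2022).

\bibitem[CG]{CG} S. Choi, W. Goldman, \emph{Topological tameness of Margulis spacetimes}, Amer. J. Math. 139 (2017).

\bibitem[DGK16]{DGK16} J. Danciger, F. Gu\'eritaud, F. Kassel, \emph{Geometry and topology of complete Lorentz spacetimes of constant curvature}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

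\bibitem[DGK18]{DGK18} J. Danciger, F. Gu\'eritaud, F. Kassel, \emph{Convex cocompactness in pseudo-Riemannian hyperbolic spaces}, Geom. Dedicata 192 (2018).

\bibitem[DGK20]{DGK20} J. Danciger, F. Gu\'eritaud, F. Kassel, \emph{Proper affine actions for right-angled Coxeter groups}, Duke Math. J. 169 (2020).

\bibitem[DR]{DR} C. Davalo, J. M. Riestenberg, \emph{Finite-sided Dirichlet domains and Anosov subgroups}, preprint, 2024.

\bibitem[GT]{GT} S. Ghosh, N. Treib, \emph{Affine Anosov representations and proper actions}, Int. Math. Res. Not. (2023).

\bibitem[GLM]{GLM} W. Goldman, F. Labourie, G. Margulis, \emph{Proper affine actions and geodesic flows of hyperbolic surfaces}, Ann. of Math. 170 (2009).

\bibitem[GGKW1]{GGKW1} F. Gu\'eritaud, O. Guichard, F. Kassel, A. Wienhard, \emph{Anosov representations and proper actions}, Geom. Topol. 21 (2017).

\bibitem[GGKW2]{GGKW2} F. Gu\'eritaud, O. Guichard, F. Kassel, A. Wienhard, \emph{Compactification of certain Clifford--Klein forms of reductive homogeneous spaces}, Michigan Math. J. 66 (2017).

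\bibitem[GKW]{GKW} O. Guichard, F. Kassel, A. Wienhard, \emph{Tameness of Riemannian locally symmetric spaces arising from Anosov representations}, preprint, 2015.

\bibitem[GW]{GW} O. Guichard, A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem[HS]{HS} P. Hartman, G. Stampacchia, \emph{On some non-linear elliptic differential-functional equations}, Acta Math. 115 (1966).

\bibitem[KL]{KL} M. Kapovich, B. Leeb, \emph{Finsler bordifications of symmetric and certain locally symmetric spaces}, Geom. Topol. 22 (2018).

\bibitem[KLP]{KLP} M. Kapovich, B. Leeb, J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. 22 (2018).

\bibitem[Kas]{Kas} F. Kassel, \emph{Proper actions on corank-one reductive homogeneous spaces}, J. Lie Theory 18 (2008).

\bibitem[KK]{KK} F. Kassel, T. Kobayashi, \emph{Poincar\'e series for non-Riemannian locally symmetric spaces}, Adv. Math. 287 (2016).

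\bibitem[KT]{KT} F. Kassel, N. Tholozan, \emph{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, arXiv:2410.08179.

\bibitem[Lab]{Lab} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem[Mar]{Mar} G. A. Margulis, \emph{Free completely discontinuous groups of affine transformations}, Soviet Math. Dokl. 28 (1983).

\bibitem[Smi14]{Smi14} I. Smilga, \emph{Fundamental domains for properly discontinuous affine groups}, Geom. Dedicata 171 (2014).

\bibitem[Smi16]{Smi16} I. Smilga, \emph{Proper affine actions on semisimple Lie algebras}, Ann. Inst. Fourier 66 (2016).

\bibitem[Smi22]{Smi22} I. Smilga, \emph{Proper affine actions: a sufficient criterion}, Math. Ann. 382 (2022).

\bibitem[Tit]{Tits} J. Tits, \emph{Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps quelconque}, J. Reine Angew. Math. 247 (1971).

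\end{thebibliography}

\end{document}
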